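\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,float,tikz,a4wide}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbf P}
\newcommand{\Aff}{\mathbf A}
\newcommand{\GG}{\mathbf G}
\newcommand{\Ex}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Hess}{Hess}

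\title{The Galois Representation of a Random Hypersurface of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Galois action on the middle cohomology of a random hypersurface of odd dimension over $\QQ$. For a monic form whose coefficients are bounded i.i.d.\ integers, non-constant modulo every prime, we prove unconditionally that the $\ell$-adic image is open in $\GSp$ with probability tending to $1$ as the degree grows. In particular, almost every monic plane curve of large degree with coefficients $0$ and $1$ has an absolutely simple Jacobian.
\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge1$ and form the random homogeneous polynomial
\begin{equation}\label{eq:model}
F=x_0^d+\dots+x_n^d+\sum_{\alpha}\xi_\alpha x^\alpha .
\end{equation}
The sum is over the remaining monomials of degree $d$, and the $\xi_\alpha$ are i.i.d.\ with a finitely supported law $\mu$ on $\ZZ$. Let $X\subset\PP^n$ be the hypersurface $F=0$. Our question is how large the image of $\Gal(\overline\QQ/\QQ)$ acting on the cohomology of $X$ is, when $\mu$ is fixed and $d\to\infty$.

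For $n=1$ this asks for the Galois group of a random polynomial. Odlyzko and Poonen \cite{OP93} conjectured that such a polynomial with coefficients $0$ and $1$ is irreducible with high probability. Breuillard and Varj\'u \cite{BV19} proved this under the extended Riemann hypothesis, and Kogler \cite{Kog26} recently proved it unconditionally. For $\mu$ uniform on a long enough interval, Bary-Soroker, Koukoulopoulos and Kozma \cite{BKK23} showed that the Galois group contains $A_d$, and Blachar, Breuillard and Kozma \cite{BBK26} that it is $S_d$.

The local counterpart of the question was taken up by Shmueli \cite{Shm23}. He showed that if $\mu$ is non-constant modulo $p$, then the Taylor coefficients of a random polynomial at a $p$-adic unit equidistribute. He deduced that the expected number of roots in $\ZZ_p^\times$ tends to $(p-1)/(p+1)$. Shen \cite{She26} extended this to all correlation functions of the unit roots.

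For $n\ge2$ the permutation action on the roots is replaced by the representation $\rho_\ell$ on $H^{n-1}(X_{\overline\QQ},\QQ_\ell)$. When $n$ is even and $X$ is smooth, $\rho_\ell$ takes values in the group $\GSp$ of symplectic similitudes of the cup product. If $d$ is fixed and the coefficients grow, Hilbert's irreducibility theorem shows that the image is almost always open \cite[\S10.6]{Ser89}; see \cite{LSTX19} for an adelic version for plane curves. That method needs coefficients which are large in terms of $d$. For hyperelliptic curves, Zarhin \cite{Zar00} reduced the simplicity of the Jacobian to the case $n=1$. For the model \eqref{eq:model} we know of no earlier result, even on the irreducibility of $\rho_\ell$ with positive probability.

We answer the question in every odd dimension. The only assumption is Shmueli's, made at all primes.

\begin{thm}\label{thm:main}
Let $n\ge2$ be even and let $\ell$ be a prime. Assume that $\xi_\alpha\bmod p$ is non-constant for every prime $p$. Then
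\[
\Pr\bigl(X\text{ is smooth and the image of $\rho_\ell$ is open in }\GSp\bigr)\longrightarrow1,\qquad d\to\infty .
\]
\end{thm}

Thus $\rho_\ell$ is almost always irreducible over every number field, which is the analogue of the Odlyzko--Poonen conjecture. Openness is the analogue of having Galois group $S_d$. The theorem applies to the coefficients $\{0,1\}$, to $\{-1,0,1\}$, and to the uniform law on any interval of at least two integers.

It does not cover the coefficients $\pm1$, which are constant modulo $2$. It also does not cover $X$ of even dimension, where the monodromy around a node has finite order. The proof gives no rate of convergence.

\begin{cor}\label{cor:main}
Under the assumptions of Theorem~\ref{thm:main}, the following hold with probability tending to $1$.
\begin{enumerate}
\item If $n=2$, the Jacobian $J$ of $X$ has $\End(J_{\overline\QQ})=\ZZ$, so it is absolutely simple. Its adelic Galois image is open in $\GSp_{2g}(\widehat\ZZ)$, where $g=\dim J$, and it satisfies the Mumford--Tate conjecture.
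\item The $\ell$-adic Tate conjecture holds for all powers of $X$ over all number fields.
\end{enumerate}
\end{cor}

\subsection{Outline of the proof of Theorem~\ref{thm:main}}
We pass a line $F+tG$ through $F$. A small Galois image produces an irrational algebraic power series $y(t)\in\QQ[[t]]$, and we contradict the product formula by bounding its radii of convergence. This is an arithmetic Lefschetz argument in the spirit of Bost \cite{Bos99} and Bost and Charles \cite{BC22}. A prime at which $X$ acquires a single node costs nothing, whatever its power in the discriminant, because the local monodromy is unipotent.

Two probabilistic inputs are needed. The first is that the finite places cost only a bounded factor. For a fixed prime this follows from equidistribution as in \cite{Shm23}. But we must also exclude two nodes modulo primes that exceed the size of the sample space. For this we prove a version of Ekedahl's sieve \cite{Eke91} for bounded coefficients.

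The second input is that the complex radius can be made larger than any constant. We show that $F$ is nearly singular in only boundedly many small regions, all close to the unit torus. Dirichlet's principle then gives a binomial $G$ that is small on all of them.

Section~\ref{sec:line} contains the deterministic criterion and Section~\ref{sec:sieve} the sieve. Sections~\ref{sec:modp} and~\ref{sec:complex} treat the finite places and the complex place. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are proved in Sections~\ref{sec:main} and~\ref{sec:cor}.

\begin{figure}[H]
\centering
\begin{tikzpicture}[>=stealth,every node/.style={rectangle,draw,minimum height=0.7cm,minimum width=2.7cm}]
\node (s) at (4,3.6) {Proposition~\ref{prop:sieve}};
\node (a) at (0,2.4) {Proposition~\ref{prop:criterion}};
\node (b) at (4,2.4) {Proposition~\ref{prop:modp}};
\node (c) at (8,2.4) {Proposition~\ref{prop:complex}};
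\node (t) at (4,1.2) {Theorem~\ref{thm:main}};
\node (k) at (4,0) {Corollary~\ref{cor:main}};
\draw[->] (s)--(b); \draw[->] (a)--(t); \draw[->] (b)--(t);
\draw[->] (c)--(t); \draw[->] (t)--(k);
\end{tikzpicture}
\caption{How the statements depend on each other.}
\end{figure}

Constants $c,C>0$ and implied constants may depend on $n$ and $\mu$. For real $\theta$ we write $\|\theta\|$ for the distance to $\ZZ$. The differences of the atoms of $\mu$ generate $\ZZ$, so
\begin{equation}\label{eq:fourier}
\bigl|\Ex\,e^{2\pi i\theta\xi_\alpha}\bigr|\le\exp(-c\|\theta\|^2).
\end{equation}

\section{Monodromy along a line}\label{sec:line}

In this section $n$ is even, $d\ge4$, and $F$ is any integer form of degree $d$ that is smooth over $\QQ$. Put
\[
\delta_p(F)=\inf\bigl\{\max(|F(x)|_p,|\partial_0F(x)|_p,\dots,|\partial_nF(x)|_p):x\in\CC_p^{n+1},\ \max_i|x_i|_p=1\bigr\}\in(0,1].
\]
A form $H$ over a field is \emph{mild} if the subscheme $H=\partial_0H=\dots=\partial_nH=0$ of $\PP^n$ has length at most $1$. That is, $H$ is smooth, or it has one singular point and the Hessian there is non-degenerate.

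An integer form $G\neq0$ of degree $d$ is \emph{admissible} if $G=0$ is a union of complex hyperplanes and $F|_\Pi$ is smooth for every non-empty intersection $\Pi$ of these hyperplanes. For a point $\Pi$ this means $F(\Pi)\ne0$.

\begin{prop}\label{prop:criterion}
Let $S$ be a finite set of primes containing $\ell$ and every $p$ for which $F\bmod p$ is not mild. Put
\[
r_p=\delta_p(F)^2p^{-1-5n(n+1)},\qquad R=\prod_{p\in S}r_p^{-1}.
\]
If $G$ is admissible and $F+tG$ is smooth for all $t\in\CC$ with $|t|\le R$, then the image of $\rho_\ell$ is open in $\GSp$.
\end{prop}

We keep these hypotheses until the end of the section. Let $\Delta(t)=\Disc(F+tG)$, let $U\subset\Aff^1_\QQ$ be the set $\Delta\neq0$, and let $\pi\colon\cX\to U$ be the family $F+tG=0$. The group $\pi_1(U,0)$ acts on the lattice $\Lambda=H^{n-1}(X_{\overline\QQ},\ZZ_\ell)$. Let $\GG$ be the Zariski closure of the image of $\rho_\ell$.

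The pairs $(H,P)$ with $P$ a singular point of $H$ form a vector bundle over $\PP^n_\ZZ$, which is proper over the space of forms. Hence the non-mild forms make up a closed subset of the space of forms over $\ZZ$. Also, near a mild form with a node $P$, the discriminant locus is a divisor which is smooth over $\ZZ$, with tangent hyperplane $\{H:H(P)=0\}$.

\begin{lem}\label{lem:zariski}
The group $\pi_1(U(\CC),0)$ surjects onto the fundamental group of the space of smooth complex forms.
\end{lem}

\begin{proof}
First, every $F+\tau G$ with $\tau\in\CC$ is mild. Otherwise $\tau$ is algebraic and all its conjugates have modulus greater than $R$. At places above $p\in S$ we have $|\tau|\ge\delta_p(F)\ge r_p$. At places above $p\notin S$ we have $|\tau|\ge1$, since $F\bmod p$ is mild. This contradicts the product formula.

Next, suppose that $F_k\to F$, and that $P_k\to P$ where $P_k$ is a singular point of $F_k+t_kG$. We claim that $G(P)\ne0$. If not, let $\Pi$ be the intersection of the hyperplanes of $G$ through $P$. Choose affine coordinates $(y,w)$ centred at $P$ with $\Pi=\{y=0\}$. Then $G=u\,g(y)$, with $u(P)\ne0$ and $g$ homogeneous of degree $m\ge1$. The function $\phi_k=F_k/u$ satisfies
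\[
\partial_w\phi_k=0,\qquad m\phi_k=\sum_i y_i\,\partial_{y_i}\phi_k\qquad\text{at }P_k .
\]
In the limit, $F|_\Pi$ is singular at $P$. This contradicts admissibility.

For constant sequences, the claim shows that the roots of $\Delta$ are simple. For $t_k\to\infty$, it shows that the roots of $\Disc(F'+tG)$ stay bounded when $F'$ is near $F$. So our line lies in the Zariski open set of lines parallel to $G$ on which the discriminant has its generic degree and simple roots. This degree is positive, because some mild form has a node outside $G=0$.

Over that open set of lines, the smooth forms make up a fibre bundle, and the fundamental group of this bundle surjects onto that of all smooth forms. Hence the image of $\pi_1(U(\CC),0)$ is a normal subgroup, and it contains a meridian of the discriminant. The discriminant is irreducible, so one meridian generates the whole group as a normal subgroup.
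\end{proof}

Local constancy of cohomology in $p$-adic families is well known, see \cite{Kis99}. We need a radius that does not depend on $d$, also for $p=\ell$.

\begin{lem}\label{lem:disc}
For every $p$, the sheaf $R^{n-1}\pi_*(\ZZ/\ell^3)$ is constant on the disc $|t|\le r_p$ over $\CC_p$.
\end{lem}

\begin{proof}
We use the \'etale cohomology of Berkovich spaces with coefficients $\ZZ/\ell^3\cong\mu_{\ell^3}$. We need three facts from \cite[\S\S5.3, 6.1, 7.1]{Ber93}. The stalks of the higher direct images under a compact map are the cohomology groups of the geometric fibres. A closed disc over an algebraically closed field has no cohomology in degrees at least $2$. Proper algebraic direct images commute with analytification.

Write $\delta=\delta_p(F)$. For $\eps\le\delta^2/p$ let $D_\eps$ be the disc $|t|\le\eps$, and let $\cX_\eps$ be the family over it. On $\cX_\eps$ we have $|F|<\delta$. So by Euler's identity, $\cX_\eps$ is covered by the $n(n+1)$ affinoids
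\[
x_i=1,\quad \max_k|x_k|\le1,\quad|\partial_jF|\ge\delta\qquad(i\ne j).
\]
Hensel's lemma in the variable $x_j$ identifies such an affinoid with the product of its fibre at $t=0$ and $D_\eps$. This moves points by at most $\eps/\delta<\delta$, so it preserves the conditions defining the other affinoids. Hence every intersection of members of the cover has the form $W\times D_\eps$, compatibly as $\eps$ decreases.

Over an algebraically closed complete field, $H^*(D_\eps,\{0\})$ is concentrated in degree $1$. There it is the group of units $u$ with $u(0)=1$, modulo $\ell^3$-th powers. On $D_{\eps/p^5}$ such a unit satisfies $|u-1|\le p^{-5}$, so it is an $\ell^3$-th power. Taking direct images to $W$, we see that the restriction
\[
H^*(W\times D_\eps,W\times\{0\})\longrightarrow H^*(W\times D_{\eps/p^5},W\times\{0\})
\]
is zero. The Mayer--Vietoris spectral sequence filters $H^*(\cX_\eps,X)$ in at most $n(n+1)$ steps, and each division of $\eps$ by $p^5$ strictly raises this filtration. So $H^*(\cX_{\delta^2/p},X)\to H^*(\cX_{r_p},X)$ is zero.

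The boundary map $H^{n-1}(X)\to H^n(\cX_{r_p},X)$ factors through this zero map. Hence every class in $H^{n-1}(X)$ extends to $\cX_{r_p}$. So the global sections of our local system generate its stalk at $0$, and it is constant.
\end{proof}

\begin{lem}\label{lem:node}
Let $p\notin S$ and $A=W(\overline\FF_p)[[t]]$. The image of $\pi_1(\operatorname{Spec}A[1/\Delta],0)$ in $\GL(\Lambda)$ lies in $\GG(\QQ_\ell)$.
\end{lem}

\begin{proof}
If $F\bmod p$ is smooth, the image is trivial. Otherwise let $B$ be the completed strict local ring of the space of forms at $F\bmod p$. The discriminant locus in $\operatorname{Spec}B$ is a regular divisor whose generic point has characteristic $0$. By Abhyankar's lemma \cite[XIII, 5.2--5.3]{SGA1}, every connected finite \'etale cover of its complement is a Kummer cover. By the Picard--Lefschetz formula in odd dimension \cite[XV]{SGA7}, the monodromy group is therefore $T^{\ZZ_\ell}$ for a unipotent $T$.

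The section $t=0$ meets the divisor with some multiplicity $v\ge1$. So the image under $\rho_\ell$ of the inertia group at $p$ contains $T^v$. Since $T$ is unipotent, $\GG(\QQ_\ell)$ contains $T^{\ZZ_\ell}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Let $\Gamma$ be the image of $\GG(\QQ_\ell)\cap\GL(\Lambda)$ in $\GL(\Lambda/\ell^3)$. The $\pi_1(U,0)$-set $\GL(\Lambda/\ell^3)/\Gamma$ defines a finite \'etale cover of $U$, and the trivial coset is a rational point above $0$. Let $Y$ be the component containing this point. Choose a generator $y$ of $\QQ(Y)$ over $\QQ(t)$ that is integral over $\ZZ[t]$, and expand it at the point as $y=\sum a_kt^k\in\QQ[[t]]$.

For $p\notin S$, Lemma~\ref{lem:node} gives $y\in A[1/p\Delta]$. As $A$ is normal, $y\in A$, so $|a_k|_p\le1$. For $p\in S$, Lemma~\ref{lem:disc} gives $|a_k|_p=O(r_p^{-k})$. The complex radius of convergence exceeds $R$. By the product formula, $a_k=0$ for large $k$. Thus $Y=U$, so $\Gamma$ contains the image of $\pi_1(U,0)$.

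By Beauville \cite{Bea86}, the monodromy group of the family of all smooth hypersurfaces of degree $d$ and odd dimension contains the level $2$ congruence subgroup of the integral symplectic group. So by Lemma~\ref{lem:zariski}, $\Gamma$ contains $1+\ell^2Z$ for every $Z\in\mathfrak{sp}(\Lambda/\ell)$. The logarithms of lifts of these elements lie in $\operatorname{Lie}\GG$ and are congruent to $\ell^2Z$ modulo $\ell^3$. Hence $\dim\GG\ge\dim\mathfrak{sp}$. The rank of $\Lambda$ is at least $4$, so $\mathfrak{sp}$ has no subalgebra of codimension $1$. Therefore $\GG\supset\Sp$.

The Lie algebra of the image of $\rho_\ell$ is normalized by $\GG$. It is not central, since the identity component of $\GG$ is not abelian. So it contains $\mathfrak{sp}$. The similitude character is a non-zero power of the cyclotomic character, so this Lie algebra is $\mathfrak{gsp}$.
\end{proof}

\section{A sieve for bounded coefficients}\label{sec:sieve}

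Let $\mathcal R_D$ be the set of polynomials in $\ZZ[z_1,\dots,z_s]$ of degree at most $D$ whose coefficients have $\ell^1$-norm at most $2^D$. A random vector $Z$ over a field is \emph{$\eps$-spread} if $\Pr(Q(Z)=0)\le\eps$ for every non-zero polynomial $Q$ of degree at most $1/\eps$.

Let $V\subset\Aff^s_\ZZ$ be an integral closed subscheme, with closure $\overline V$ in $\PP^s_\ZZ$. If $V$ lies over a prime $p$, its \emph{complexity} is $\deg\overline V\cdot\log p$. Otherwise it is $\deg\overline V_\QQ$ plus the height of $\overline V$ for the Fubini--Study metric. Dimension means Krull dimension. In this section constants depend only on $s$ and $e$.

\begin{prop}\label{prop:sieve}
Let $T\ge2$, let $V$ have dimension $m<e$ and complexity at most $T$, and let $\cS$ be a set of closed points of $V$. Let $\tau\in\mathcal R_T^e$. Let $\sigma_0,\dots,\sigma_m$ be independent random elements of $\mathcal R_T^e$ such that each $\sigma_i(z)$ is $\eps$-spread for every $z\in\cS$. Then
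\[
\Pr(\tau+\sigma_0+\dots+\sigma_m\text{ has a zero in }\cS)\le T^C\eps^c .
\]
\end{prop}

There is no restriction on the residue fields of the points of $\cS$. The proof uses an auxiliary polynomial, much as in the degree reduction of Guth and Katz \cite{GK10}.

We use the arithmetic B\'ezout inequality \cite[\S3.2]{BGS94} in the following form. If $g\in\mathcal R_D$ is non-zero on $V$, then its homogenization of degree $D$ cuts $\overline V$ in components of dimension $m-1$ whose complexities add up to $O(DT)$.

\begin{lem}\label{lem:hilbert}
Let $m\ge1$, and let $h(D)$ be the logarithm of the number of restrictions to $V$ of elements of $\mathcal R_D$. Then $D^m\ll h(D)\ll T^2D^m$ for $D\ge C$.
\end{lem}

\begin{proof}
Suppose $V$ lies over a prime. Polynomials with coefficients $0$ and $1$ in $m$ algebraically independent coordinates give the lower bound. The Hilbert function of a reduced projective scheme of pure dimension $m$ is at most $(D+1)^m$ times its degree \cite{Cha89}. This gives the upper bound.

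Now suppose $V$ is flat over $\ZZ$. For the lower bound use $m-1$ independent coordinates and coefficients in $[0,2^{D/2}]$. By B\'ezout's inequality, the primes $p$ for which an element of $\mathcal R_{D+1}$ that is non-zero on $V$ vanishes on the fibre $\overline V_p$ satisfy $\sum\log p\ll DT$. So the restriction to $V$ of $g\in\mathcal R_D$ is determined by the restrictions of its homogenization to the reduced fibres with $p\le CDT$. These fibres have dimension $m-1$ and degree at most $T$, and the upper bound follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sieve}]
We use induction on $m$. If $m=0$ then $V$ is a point and the probability is at most $\eps$. Let $m\ge1$, and write $v=\tau+\sigma_m$ and $u=\sigma_0+\dots+\sigma_{m-1}$. Let $D$ be an integer with $T^{C}\le D\le1/\eps$, for a large $C$. Take independent copies $u_1,\dots,u_k$ of $u$, where $k=\lfloor D^{m+1/2}\rfloor$.

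Consider the polynomials $Q(z,y)$ of degree at most $D$ in $y=(y_1,\dots,y_e)$ with coefficients in $\mathcal R_D$. By Lemma~\ref{lem:hilbert}, they have at least $\exp(cD^{2m+1})$ restrictions to $V\times\Aff^e$. Each $Q(z,-u_i(z))$ lies in $\mathcal R_{D'}$ for some $D'=O(DT)$. So the $k$-tuple of these has at most $\exp(T^{O(1)}D^{2m+1/2})$ restrictions to $V$. Taking a difference, we find a $Q$, non-zero on $V\times\Aff^e$ and independent of $v$, with
\[
Q(z,-u_i(z))=0\quad\text{on }V,\qquad i=1,\dots,k.
\]

Let $E$ be the event that some $q\in\mathcal R_{D'}$, non-zero on $V$, vanishes at all zeros in $\cS$ of all the $v+u_i$. We claim that $\Pr(E)\ge1-\eps$. Choose a coefficient $q_0$ of $Q$ that is non-zero on $V$. If it vanishes on $\cS$, take $q=q_0$. Otherwise choose $z_0\in\cS$ with $q_0(z_0)\ne0$, and take $q(z)=Q(z,v(z))$. This vanishes at the required points, and $q(z_0)\ne0$ with probability at least $1-\eps$.

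Now fix $v$, and let $P(v)$ be the probability that $v+u$ has a zero in $\cS$. Fix also $q\in\mathcal R_{D'}$, non-zero on $V$. By B\'ezout's inequality and induction, $v+u$ has a zero in $\cS\cap\{q=0\}$ with probability at most $\beta=D^{O(1)}\eps^c$. If $P(v)>\beta+D^{-1/4}$, then each $v+u_i$ independently has a zero in $\cS\cap\{q\ne0\}$ with probability at least $D^{-1/4}$. A union bound over the restrictions of $q$ to $V$ then gives
\[
\Pr(E\mid v)\le\exp\bigl(h(D')-kD^{-1/4}\bigr)\le\tfrac12 .
\]
So such $v$ have probability at most $2\eps$, and
\[
\Ex P(v)\le2\eps+D^{O(1)}\eps^c+D^{-1/4}.
\]
Take $D=\lceil T^C\eps^{-c'}\rceil$ with $c'$ small. If this exceeds $1/\eps$, the proposition is trivial.
\end{proof}

\section{Singular points modulo primes}\label{sec:modp}

From now on $F$ is the random form of Theorem~\ref{thm:main} and $d$ is large. For fixed $j\ge1$ put
\[
G_j=x^\gamma(x_0^j-x_1^j),
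\]
where $x^\gamma$ is a monomial of degree $d-j$ with all exponents at least $d/(n+2)$.

\begin{prop}\label{prop:modp}
The following hold as $d\to\infty$.
\begin{enumerate}
\item For fixed $M\ge2$, the form $F\bmod p$ is mild for all $p>M$ with probability $1-O(1/M)-o(1)$.
\item For fixed $p$, we have $\lim_{\delta\to0}\limsup_d\Pr(\delta_p(F)<\delta)=0$.
\item For fixed $j$, the form $G_j$ is admissible with probability $1-o(1)$.
\end{enumerate}
\end{prop}

Put $K_1=\lfloor\log^6d\rfloor$, $K_2=\lfloor\log^{60}d\rfloor$ and $K_3=\lfloor\log^{200n}d\rfloor$. A \emph{ratio} of a point $P\in\PP^n(\overline\FF_p)$ is a quotient $x_j/x_i$ of two non-zero coordinates with $i\ne j$. Only the $n+1$ coordinate points have no ratio. They never lie on $X$, and we exclude them from all points and subschemes below.

We call $P$ \emph{torsion} if all its ratios have order at most $2K_3^2$. We call it \emph{$K$-free} if it has a ratio $a$ of order greater than $2K^2$ with $\#\FF_p(a)>\exp(K^3)$.

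A \emph{$K$-polynomial} is a non-zero polynomial of degree at most $K$ with coefficients $0,\pm1$. Its complex roots have modulus less than $2$. By Dimitrov \cite{Dim19}, a non-zero algebraic integer of degree at most $K$ whose conjugates all have modulus less than $2^{1/4K}$ is a root of unity. Hence:
\begin{equation}\label{eq:dimitrov}
\parbox{0.8\textwidth}{if $g_1,g_2$ are $K$-polynomials, every non-zero common complex root of $g_1(Z)$ and $g_2(Z^{4K})$ is a root of unity of order at most $2K^2$.}
\end{equation}

\begin{lem}\label{lem:recurrence}
Let $Y\subset\PP^n$ be a subscheme over $\overline\FF_p$ of length at most $m\le d/10$. Let $\lambda$ be a linear form on $H^0(Y,\cO(d))$ which is non-zero on the component at $P$, and let $a=x_j/x_i$ be a ratio of $P$. Then for some monomial $x^\beta$ of degree $m$, the numbers
\[
c_u=\lambda(x^\beta x_i^{d-m-u}x_j^u),\qquad m\le u\le d-2m,
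\]
are consecutive terms of a two-sided linear recurrence whose minimal polynomial has degree at most $m$ and vanishes at $a$.
\end{lem}

\begin{proof}
These monomials vanish on the components of $Y$ where $x_ix_j=0$. On the rest of $Y$, the function $x_j/x_i$ is a unit and satisfies a polynomial of degree at most $m$. Let $g$ be the least common multiple of the minimal polynomials obtained from all $\beta$. The monomials $x^\beta$ span $H^0(Y,\cO(m))$, so $\lambda$ kills the multiples of $g(x_j/x_i)$ on the component at $P$. Hence $g(a)=0$.
\end{proof}

In particular, if a polynomial $g=\sum g_iZ^i$ satisfies $\sum_i g_ic_{u+i}=0$ for $m$ consecutive $u$, then $g(a)=0$. The next lemma follows the method of Konyagin \cite{Kon92}, cf.\ \cite{BV19,BBK26}.

\begin{lem}\label{lem:equi}
Let $Y\subset\PP^n_{\FF_p}$ be a subscheme of length $m$ with $p^m\le2^{K_3}$. If $p>d^{1/4}$, assume that it has no torsion point. Then $\Pr(F|_Y=0)\le2p^{-m}$.
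\end{lem}

\begin{proof}
Write $K=K_3$. Let $\lambda\ne0$ be an $\FF_p$-linear form on $H^0(Y,\cO(d))$, and take $a$ and $c_u\in\FF_p$ from Lemma~\ref{lem:recurrence}. By Fourier inversion and \eqref{eq:fourier}, it is enough to prove that $\sum_u\|c_u/p\|^2\ge d^{1/3}$. Any $K$ consecutive terms include a non-zero one. This settles the case $p\le d^{1/4}$.

Let $p>d^{1/4}$. It is enough to show that any $10K^2$ consecutive terms include one with $\|c_u/p\|\ge1/(K+1)$. If not, lift these terms to integers of modulus less than $p/(K+1)$. Since $p^m<2^{K+1}$, the pigeonhole principle gives $K$-polynomials $g_1,g_2$ such that $g_1(Z)$ and $g_2(Z^{4K})$ annihilate $(c_u)$. The lifts are so small that they satisfy both recurrences over $\ZZ$.

The monic greatest common divisor $g$ of $g_1(Z)$ and $g_2(Z^{4K})$ lies in $\ZZ[Z]$. It is a sum of multiples of them in $\QQ[Z]$ of degree at most $5K^2$. So $g$ annihilates the lifts at $K$ consecutive positions, and $g(a)=0$. By \eqref{eq:dimitrov}, $a$ has order at most $2K^2$. But $P$ is not torsion, so we may choose $a$ of larger order.
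\end{proof}

For points of large degree we replace equidistribution by spreading. Let $B=(2n+2)^2$. For $1\le b\le B$, the $b$-th \emph{block} consists of the monomials whose second largest exponent lies in $[bd/10B,(b+1)d/10B)$.

\begin{lem}\label{lem:spread}
Let $K\in\{K_1,K_2\}$. Let $Y\subset\PP^n$ be a subscheme over $\overline\FF_p$ of length $e\le2n+2$, all of whose points are $K$-free. Assume that $Y$ has a single point or that $p>\exp(K)$. Let $\sigma$ be restriction to $H^0(Y,\cO(d))\cong\overline\FF_p^{\,e}$. If $F'$ is the part of $F$ lying in $e$ of the blocks, then $\sigma(F')$ is $\exp(-K^{1/3})$-spread.
\end{lem}

\begin{proof}
Let $Z$ be the image under $\sigma$ of the part of $F$ in one block, and put $\eta=\exp(-K^{1/2})$. We first show that
\begin{equation}\label{eq:additive}
\sup_b\Pr(A(Z)=b)\le\eta
\end{equation}
for every non-zero additive polynomial $A$ of degree at most $\exp(K^{2/5})$.

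Write $A=\sum_h\lambda_h^{p^h}$ with $\lambda_h$ linear. On forms over $\FF_p$, the map $A\circ\sigma$ agrees with a linear form on the union of the Frobenius twists of $Y$ with $p^h\le\exp(K^{2/5})$. Our assumptions make these twists disjoint. So this linear form is non-zero, and Lemma~\ref{lem:recurrence} applies with $m\ll K^{2/5}$ and with a ratio $a$ as in the definition of $K$-free. The block contains $\gg d$ consecutive terms of the resulting sequence $c_u$.

For $J=1$ or for $J=4K$, no $K$-polynomial vanishes at $a^J$. Indeed, suppose that $g_1(a)=g_2(a^{4K})=0$. Let $g\in\ZZ[Z]$ be a monic irreducible factor of $g_1$ with $g(a)=0$. By \eqref{eq:dimitrov} it is coprime to $g_2(Z^{4K})$. Its Mahler measure is at most $K+1$, so
\[
\#\FF_p(a)\le\bigl|\operatorname{Res}\bigl(g,g_2(Z^{4K})\bigr)\bigr|\le(K+1)^{K+4K^2}<\exp(K^3),
\]
a contradiction.

Among the terms $c_u$ in the block, choose a maximal family with distinct subset sums, and let $t$ be its size. Every $c_u$ in the block is a combination of this family with coefficients $0,\pm1$. For a fixed $u$ at the start of the block, the vectors
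\[
\Bigl(\sum_{i=0}^K\epsilon_i\,c_{u+iJ+v}\Bigr)_{0\le v<m},\qquad\epsilon\in\{0,1\}^{K+1},
\]
are distinct by the choice of $J$. Hence $2^{K+1}\le(2K+3)^{tm}$, so $t\gg K^{3/5}/\log K$. The law $\mu$ dominates $c$ times the uniform law on two atoms that are distinct modulo $p$. So the probability in \eqref{eq:additive} is at most $(1-c/2)^t\le\eta$.

Next, a subgroup of $\overline\FF_p^{\,e}$ lying on a hypersurface of degree $D$ is killed by a non-zero additive polynomial of degree at most $D$. To see this, take $Q\neq0$ of least degree vanishing on the subgroup. For $y$ in the subgroup, $Q(x+y)-Q(x)$ has smaller degree and vanishes on it, so it is zero. Then $Q(x+y)-Q(x)-Q(y)$ has smaller degree in $y$ and vanishes for $y$ in the subgroup, so it is zero too.

We finish by decoupling, cf.\ \cite{FKS23}. For $j<e$, let $P_j(D)$ be the supremum of the probability that the sum of the contributions of $j+1$ blocks lies in a given algebraic set of dimension at most $j$ and total degree at most $D$. Then $P_0(D)\le D\eta$. Let $V$ be irreducible of degree at most $D\le\exp(K^{2/5})$, and let $Z'$ be an independent copy of $Z$. The stabilizer of $V$ lies in a translate of $V$, so by \eqref{eq:additive} it contains $Z-Z'$ with probability at most $\eta$. Otherwise $(V-Z)\cap(V-Z')$ has smaller dimension than $V$ and total degree at most $D^2$. The Cauchy--Schwarz inequality gives
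\[
P_j(D)\le D\bigl(\eta+P_{j-1}(D^2)\bigr)^{1/2}.
\]
For $D=\exp(K^{1/3})$ we obtain $P_{e-1}(D)\le(2D)^e\eta^{2^{-e}}\le1/D$.
\end{proof}

Grouping the blocks in sets of $e$, we can therefore apply Proposition~\ref{prop:sieve} to the jets of $F$ in affine charts, with $T=d^2$. We condition on the unused coefficients.

\begin{proof}[Proof of Proposition~\ref{prop:modp}]
Put $p_0=\exp(K_1^3)$.

\emph{Step 1: with probability $1-o(1)$, there is no singular torsion point modulo any $p>d^{1/4}$.}
Such a point is a reduction of one of $(\log d)^{O(1)}$ points $\zeta$ whose coordinates are $0$ or roots of unity, in a field of degree $(\log d)^{O(1)}$. Say $\zeta_0=1$ and $\zeta_1\ne0$. By \eqref{eq:fourier}, a sum of $k$ copies of $\xi_\alpha$ takes a given value with probability $O(k^{-1/2})$, and a given value modulo $p$ with probability $O(k^{-1/2}+1/p)$.

Apply this to the coefficients of $x_0^{d-u-1}x_1^ux_2$ with $\zeta_1^u=1$. We get $\partial_2F(\zeta)\ne0$ outside probability $O(d^{-1/4})$. In that case $\partial_2F(\zeta)$ has $(\log d)^{O(1)}$ prime ideal divisors. It does not involve the coefficients of $x_0^{d-u}x_1^u$. Using these, each of those prime ideals that lies above some $p>d^{1/4}$ divides $F(\zeta)$ with probability $O(d^{-1/4})$. A union bound completes the step.

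\emph{Step 2: with probability $1-o(1)$, $F$ is mild modulo all $p>p_0$.}
For these primes every non-torsion point is $K_1$-free. Two singular points $P\ne Q$ give $2n+2$ equations on $\Aff^{2n}_\ZZ$, which has dimension $2n+1$. A singular point $P$ with a direction $w$ such that $\Hess F(P)w=0$ gives $2n+1$ equations on $\Aff^{2n-1}_\ZZ$, which has dimension $2n$. In both cases the equations say that $F$ vanishes on a subscheme whose length is their number. By Lemma~\ref{lem:spread} and Proposition~\ref{prop:sieve}, a solution with non-torsion points exists with probability at most $d^C\exp(-c\log^2d)$.

\emph{Step 3: with probability $1-o(1)$, there is no $K_2$-free singular point modulo any $p\le p_0$.}
Apply the same two results to the $n+1$ equations of a singular point on $\Aff^n_{\FF_p}$. The total probability is at most $p_0\,d^C\exp(-c\log^{20}d)=o(1)$.

\emph{Step 4: proof of (1).}
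Let $p\le p_0$. If $\#\FF_p(a)>\exp(K_2^3)$, then $a$ has degree, and hence order, greater than $2K_2^2$. So a point that is not $K_2$-free has a residue field of size $\exp(O(K_2^{3n}))$. Thus Lemma~\ref{lem:equi} covers all singular points not excluded by Steps 1 and 3. A closed singular point of this kind and of degree $k$ exists with probability
\begin{equation}\label{eq:degree}
O(p^{nk}\cdot p^{-(n+1)k})=O(p^{-k}).
\end{equation}
Two rational singular points exist with probability $O(p^{2n}p^{-2n-2})$. For odd $p$, a degenerate rational one exists with probability $O(p^{2n-1}p^{-2n-1})$. So each $p>M$ contributes $O(p^{-2})$, and (1) follows.

\emph{Step 5: proof of (2).}
By Step 3 and \eqref{eq:degree}, all singular points modulo $p$ have degree at most $k$, outside probability $O(p^{-k})+o(1)$. So it is enough to treat the residue disc of one closed point $P$. Say $x_0=1$ and $x_1(P)\ne0$. Let $\cO=W[[t_1,\dots,t_n]]$ be the completed local ring of $\PP^n_\ZZ$ at $P$, where $W$ is the ring of Witt vectors of the residue field. Let $\mathfrak m$ be its maximal ideal.

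As in \cite{Shm23}, the image of $F$ in each $\cO/\mathfrak m^k$ tends to the uniform law. Indeed, a non-trivial character is non-trivial on some monomial $x^\beta$, and $x^\beta x_1^u=x^\beta$ in this ring for a positive proportion of the $u$. So \eqref{eq:fourier} applies.

By Nakayama's lemma, the condition $\mathfrak m^k\subset(f,\partial_1f,\dots,\partial_nf)$ depends only on $f\bmod\mathfrak m^{k+2}$. It implies that $\max(|f|_p,|\partial_if|_p)\ge p^{-k}$ on the residue disc. So it remains to show that $\cO/(f,\partial_1f,\dots,\partial_nf)$ is finite for Haar almost every $f\in\cO$.

We use Poonen's decoupling \cite{Poo04}. Adding $t_i\,g(t_1^p,\dots,t_n^p)$ to $f$ preserves Haar measure. Modulo $p$, it adds $g(t_1^p,\dots,t_n^p)$ to $\partial_if$ and fixes the other derivatives. Such series have infinite image modulo any non-maximal prime containing $p$. So almost surely $\partial_if$ avoids the minimal primes of $(p,\partial_1f,\dots,\partial_{i-1}f)$, for each $i$. Then $\cO/(\partial_1f,\dots,\partial_nf)$ is finite over $\ZZ_p$. Adding a random constant to $f$ shows that almost surely $f$ becomes a unit in this ring after inverting $p$. This proves (2).

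\emph{Step 6: proof of (3).}
Fix a prime $p\equiv1\pmod j$. Each intersection $\Pi$ of hyperplanes of $G_j$ reduces to a linear subspace over $\FF_p$. Step 3 and \eqref{eq:degree} apply to first order neighbourhoods inside this subspace. So $F|_\Pi$ is singular modulo $p$ with probability $O(1/p)+o(1)$. Smoothness modulo $p$ implies smoothness over $\CC$, and $p$ can be taken arbitrarily large.
\end{proof}

\section{Nearly singular points over \texorpdfstring{$\CC$}{C}}\label{sec:complex}

\begin{prop}\label{prop:complex}
For all $R,\eps>0$ there is a $J$ with the following property. For large $d$, with probability at least $1-\eps$, there is a $j\le J$ such that $F+tG_j$ is smooth for all $t\in\CC$ with $|t|\le R$.
\end{prop}

We split $\PP^n(\CC)$ into $(n+1)!$ regions according to the order of the $|x_i|$. The law of $F$ is symmetric, so we describe only the region $1=x_0\ge|x_1|\ge\dots\ge|x_n|$.

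For $1\le i\le n$, let $L_i$ be the largest power of $2$ not exceeding $\min(d,1/(1-|x_i|))$. We call $(L_1,\dots,L_n)$ the \emph{type} of $x$, and put
\[
L=L_1,\qquad N=L_1\cdots L_n,\qquad w_i=L_ix_i .
\]
In this section all derivatives are taken in the variables $w$, and $|H|_*=|H|+|\nabla H|$. Let $\cN_A$ be the set of points, in all regions, where
\[
|F|_*\le A\exp\bigl(-\sqrt{d/L_n}\bigr).
\]

\begin{lem}\label{lem:clusters}
We have $\lim_{A\to0}\limsup_d\Pr(\cN_A\ne\emptyset)=0$. Moreover, for all $A,\eps>0$ there is a $K$ such that for large $d$, with probability at least $1-\eps$, the set $\cN_A$ is covered by $K$ balls of radius $K/d$ in the variables $x$, centred on the unit torus.
\end{lem}

Cover the points of a given type by $O(N)$ \emph{cells}. These are polydiscs of radius $1/32$ in $w$, centred at points of that type, whose doubles have bounded overlap. On the concentric polydisc of radius $1/4$, the monomial $x^\alpha$ and its first two derivatives are
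\begin{equation}\label{eq:monomial}
O\Bigl(\exp\bigl(-c\textstyle\sum_{i\ge1}\alpha_i/L_i\bigr)\Bigr).
\end{equation}
So $F=O(N)$ there. A holomorphic function of size $O(N)$ on this polydisc is approximated on the doubled cell, with two derivatives and to within any fixed power of $1/L$, by a Taylor polynomial of degree $O(\log L)$.

Let $C_0$ be a large constant, to be fixed in Lemma~\ref{lem:ball}. A cell is \emph{real} if its centre has $|\operatorname{Im}w_i|\le C_0$ for all $i$. There are $O(1)$ real cells of each type. We treat in turn bounded $L$, the real cells, and the other cells. For one variable, the first lemma is due to Michelen and Yakir \cite{MY25}.

\begin{lem}\label{lem:series}
The power series $f=1+\sum_{\alpha\ne0}\xi_\alpha x^\alpha$ in $x_1,\dots,x_n$ almost surely has no singular zero in the open unit polydisc. Consequently, for fixed $A$ and $L_0$, the set $\cN_A$ has a point with $L<L_0$ with probability $o(1)$.
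\end{lem}

\begin{proof}
Since $f(0)=1$, by symmetry it is enough to treat a compact set $B$ on which $x_1\ne0$. Let $E$ be the set of series with a singular zero in $B$. Fix $f$. By the \L ojasiewicz gradient inequality there are $\theta<1$ and $c>0$, depending on $f$, such that $|\nabla f|\ge c|f|^\theta$ at the points of $B$ where $|f|\le c$. For $b\neq0$, a singular zero of $f+bx_1^k$ in $B$ has $|f|=|bx_1^k|$ and $|\nabla f|\ll k|bx_1^k|$. This is impossible for large $k$.

Let $f_k$ be obtained from $f$ by resampling the coefficient of $x_1^k$. By dominated convergence, $\Pr(f_k\in E,\ f_k\ne f)\to0$. This probability is at least $(1-\max\mu)\Pr(f\in E)$. So $\Pr(f\in E)=0$.

For the last assertion, couple the forms $F$ so that they converge to $f$ locally uniformly as $d\to\infty$. If $\cN_A$ has a point with $L<L_0$ for infinitely many $d$, then $f$ has a singular zero.
\end{proof}

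In the next three lemmas, $L$ is large in terms of $A$.

\begin{lem}\label{lem:real}
A real cell contains a point with $|F|_*\le A$ with probability at most $L^{-1/7}$.
\end{lem}

\begin{proof}
On the cell, $x_1=s+O(1/L)$ with $s=\pm1$. Put $b=\lfloor L^{1/3}\rfloor$, $m_0=1$ and $m_i=x_i^{\lceil L_i/4\rceil}$. Let $S_i$ be the sum over $1\le u\le b$ of $s^u$ times the coefficient of $m_ix_1^u$. On the cell we have, together with first derivatives,
\[
F=F^\flat+\sum_{i=0}^nS_im_i+O(b^2/L),
\]
where $F^\flat,S_0,\dots,S_n$ are independent. Condition on $F^\flat$.

The matrix $\mathsf M(w)$ with columns $(m_i,\nabla m_i)$ is triangular, and has a bounded inverse on the polydisc of radius $1/4$. If $|F|_*\le A$ at $w$, then $S=(S_i)$ is within $O(A+1)$ of $-\mathsf M(w)^{-1}(F^\flat,\nabla F^\flat)(w)$. Replace this map $\CC^n\to\CC^{n+1}$ by its Taylor polynomial. We find that $S$ is within $\ell^1$-distance $\rho=O(A+1)$ of a fixed complex hypersurface $Q=0$ of degree $D=(\log L)^{O(1)}$.

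It follows that $|\partial_i\partial^\beta Q(S)|>|\partial^\beta Q(S)|/2\rho$ for some $i$ and $\beta$. Otherwise $Q(S)\ne0$, and Taylor's formula gives $|Q-Q(S)|\le(e^{1/2}-1)|Q(S)|$ on that ball. So on the line through $S$ in direction $i$, the polynomial $\partial^\beta Q$ is non-zero and has a root within $2\rho D$ of $S$. In a box of side $B=\sqrt b\log L$ this leaves at most $\rho D^{O(1)}B^n$ integer points.

By \eqref{eq:fourier}, each value of $S$ has probability $O(b^{-(n+1)/2})$. By Hoeffding's inequality, $S$ leaves the box centred at its mean with probability $O(\exp(-c\log^2L))$. The total is at most $\rho(\log L)^{O(1)}b^{-1/2}$.
\end{proof}

Call a cell \emph{regular} if the argument $\theta$ of $x_1$ at its centre satisfies $\|2m\cos\theta\|\ge L^{-1/5}$ for $1\le m\le L^{1/15}$. For each $m$ the excluded $\theta$ form $O(m)$ intervals of total length $O(L^{-1/10})$. So only $O(NL^{-1/30})$ cells are irregular. Put $\rho_0=L^{-1/20}$ for a regular cell and $\rho_0=1$ otherwise.

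Let $b=\lfloor L/8n\rfloor$. For $\nu=1,2$, let $I_\nu$ be the set of exponents $\alpha$ with $\nu b\le\alpha_1<(\nu+1)b$ and $0\le\alpha_i\le\lceil L_i/8n\rceil$ for $i\ge2$. Write $v_\alpha=(x^\alpha,\nabla x^\alpha)\in\CC^{n+1}$.

\begin{lem}\label{lem:ball}
Let $x$ lie in the double of a non-real cell. For $\rho\ge\rho_0$, $y\in\CC^{n+1}$ and $\nu=1,2$,
\[
\Pr\Bigl(\Bigl|\sum_{\alpha\in I_\nu}\xi_\alpha v_\alpha-y\Bigr|\le\rho\Bigr)\ll(\rho^2/N)^{n+1}.
\]
\end{lem}

\begin{proof}
For $\tau\in\CC^{n+1}$ put $z_\alpha=\tau\cdot v_\alpha$ and $s_\alpha=\operatorname{Re}z_\alpha$. In each variable, the Gram matrix of the vectors $(x_i^{\alpha_i},\alpha_ix_i^{\alpha_i-1}/L_i)$ has least eigenvalue $\gg L_i$. Taking tensor products, $\sum|z_\alpha|^2\gg N|\tau|^2$. Since the cell is not real, $|1-x_i^2|\ge(C_0-1)/L_i$ for some $i$. Partial summation in $\alpha_i$ gives $\sum z_\alpha^2=O(N|\tau|^2/C_0)$. For $C_0$ large we conclude that
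\begin{equation}\label{eq:span}
\sum_{\alpha\in I_\nu}s_\alpha^2\gg N|\tau|^2 .
\end{equation}

By Esseen's inequality \cite[Lemma 7.17]{TV06} and \eqref{eq:fourier}, our probability is
\[
\ll\rho^{2n+2}\int_{|\tau|\le1/\rho}\exp\Bigl(-c\sum\|s_\alpha\|^2\Bigr)\,d\tau .
\]
If $|\tau|\le c_1$ for a small constant $c_1$, then $\|s_\alpha\|=|s_\alpha|$. By \eqref{eq:span}, this range contributes $O(N^{-n-1})$ to the integral. This proves the lemma for $\rho\ge1$.

Now let the cell be regular and $c_1\le|\tau|\le L^{1/20}$. Then $|s_\alpha|\ll L^{1/20}$. If $s_\pm$ are the two neighbours of $s_\alpha$ in the direction $\alpha_1$, we have
\[
s_++s_--2s_\alpha\cos\theta=O(|\tau|/L).
\]
If all three numbers are within $L^{-1/5}/8$ of integers, regularity forces the integer nearest to $s_\alpha$ to be $0$. So in every case $\|s_-\|^2+\|s_\alpha\|^2+\|s_+\|^2\gg L^{-1/2}s_\alpha^2$. The two extreme values of $\alpha_1$ contribute only $O(N|\tau|^2/L)$ to \eqref{eq:span}. Hence $\sum\|s_\alpha\|^2\gg\sqrt N$, and this range of $\tau$ is negligible.
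\end{proof}

\begin{lem}\label{lem:count}
Let $\eta\le A$. The expected number of non-real cells of a given type that contain a point with $|F|_*\le\eta$ is $O\bigl(\eta^2(d/L_n)^n+L^{-1/40}\bigr)$.
\end{lem}

\begin{proof}
Fix a non-real cell and let $\Omega$ be its double. Put $\rho=\max(\eta,\rho_0)$, $g=F/\sqrt N$ and $\delta^2=\rho/\sqrt N$. For a function $u$ write
\[
\mathcal J_u=\det\bigl(1+(\Hess u)^*\Hess u\bigr).
\]
This is the sum of the squared moduli of all minors of $\Hess u$, including the empty one.

Suppose $|F|_*\le\eta$ at a point of the cell. Consider the graph of the holomorphic map $(\nabla g,g/\delta)$, and its part in the ball of radius $\delta$ around the corresponding point. By Lelong's inequality this part has volume $\gg\delta^{2n}$. On it $|g|\le2\delta^2$ and $|\nabla g|\le2\delta$, so the volume element is $O(\mathcal J_g)\,dw$. Let $\chi$ be the indicator function of these two inequalities. We have shown that
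\begin{equation}\label{eq:lelong}
\int_\Omega\chi\,\mathcal J_g\,dw\gg\delta^{2n}.
\end{equation}

Write $g=h+g_1+g_2$, where $h=\Ex g$ and $g_1$ is the centred contribution of $I_1$. Put $Y_\nu=1+|\nabla g_\nu|+|\Hess g_\nu|$. By \eqref{eq:monomial}, each moment of $Y_\nu$ is bounded. Where $\chi=1$ we have $1+|\nabla h|\le Y_1+Y_2$. Hence
\[
\chi\,\mathcal J_g\ll\chi\,\Phi\,(Y_1^{4n+2}+Y_2^{4n+2}),\qquad\text{where }\Phi=\mathcal J_h\,(1+|\nabla h|)^{-2n-2}.
\]
The set defining $\chi$ is covered by $O(\delta^{-2n})$ balls of radius $\delta^2$. So by Lemma~\ref{lem:ball}, $\chi=1$ has probability $O(\delta^{2n+4})$, whether we condition on $g_1$ or on $g_2$. By Markov's inequality, \eqref{eq:lelong} holds with probability
\begin{equation}\label{eq:cell}
\ll\delta^4\int_\Omega\Phi\,dw\le\frac{\eta^2+\rho_0^2}{N}\int_\Omega\Phi\,dw .
\end{equation}

To integrate $\Phi$, consider the minor of $\Hess h$ with rows $I$ and columns $I'$, of size $k$. Fix the variables outside $I'$. The minor is then the Jacobian of the map $w_{I'}\mapsto(\partial_ih)_{i\in I}$. By B\'ezout's theorem, each fibre of this map has at most $d^k$ isolated points. So by a change of variables, the corresponding term of $\Phi$ has integral $O(d^k)$ in $w_{I'}$. Each other variable ranges over a set of area $O(d)$. Therefore the integral of $\Phi$ over all doubled cells of our type is $O(d^n)$, which is $O(N(d/L_n)^n)$.

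On a single $\Omega$ we may replace $h$ by its Taylor polynomial, and the same argument gives $\int_\Omega\Phi\,dw\ll\log^nL$. Now sum \eqref{eq:cell} over the cells, using the first bound for the term $\eta^2$ and the second for the term $\rho_0^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:clusters}]
There are $O(\log^n2L)$ types with a given $L$, and $O(\log^n(2d/L_n))$ with a given $L_n$. Sum Lemma~\ref{lem:real}, and Lemma~\ref{lem:count} with $\eta=A\exp(-\sqrt{d/L_n})$, over the types with $L\ge L_0$. The expected number of cells that contain a point of $\cN_A$ of their own type is $O(A^2+L_0^{-1/50})$. Those with $d/L_n\ge K$ contribute $O(A^2/K+L_0^{-1/50})$. A cell with $d/L_n<K$ lies within $O(K/d)$ of a point of the unit torus. Both assertions now follow from Markov's inequality and Lemma~\ref{lem:series}, on taking $L_0$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:complex}]
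In every region, the two monomials of $G_j$ contain the smallest coordinate to a power at least $d/(n+2)$. So, uniformly in $j$,
\[
|G_j|_*\ll(d/L_n)\exp(-cd/L_n)\ll\exp\bigl(-\sqrt{d/L_n}\bigr).
\]
Hence for $|t|\le R$, every singular point of $F+tG_j$ lies in $\cN_{CR}$.

By Lemma~\ref{lem:clusters} there are $A_0>0$ and $K$ such that, with probability at least $1-\eps$, the set $\cN_{A_0}$ is empty and $\cN_{CR}$ is covered by $K$ balls as in that lemma. On these balls $L_n\gg_Kd$, so
\[
|F|_*\gg_KA_0,\qquad|G_j|_*\ll_K|x_0^j-x_1^j|+j/d .
\]
Given $a>0$, Dirichlet's principle gives a $j\le J(K,a)$ with $|x_0^j-x_1^j|\le a$ at all $K$ centres. Choose $a$ small in terms of $K$, $A_0$ and $R$. Then for large $d$ we have $R|G_j|_*<|F|_*$ on the balls. So $F+tG_j$ has no singular point.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
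Let $\eps>0$. By parts (1) and (2) of Proposition~\ref{prop:modp}, we can choose $M\ge\ell$ and then $\delta>0$ with the following property. For large $d$, with probability at least $1-\eps$, the form $F\bmod p$ is mild for all $p>M$, and $\delta_p(F)\ge\delta$ for all $p\le M$. In particular, $X$ is then smooth. Put
\[
R=\prod_{p\le M}\delta^{-2}p^{1+5n(n+1)},
\]
which does not depend on $d$.

Take $J$ from Proposition~\ref{prop:complex}. By part (3) of Proposition~\ref{prop:modp}, the forms $G_1,\dots,G_J$ are all admissible with probability $1-o(1)$. So with probability at least $1-2\eps-o(1)$, the hypotheses of Proposition~\ref{prop:criterion} hold for $S=\{p\le M\}$ and some $G=G_j$. Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\section{Jacobians and Tate classes}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Assume that $X$ is smooth and that the image of $\rho_\ell$ is open.

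(1) An endomorphism of $J_{\overline\QQ}$ commutes with an open subgroup of $\GSp$. So it acts as a scalar on the Tate module, and lies in $\ZZ$.

Cadoret \cite{Cad15} proved the following for an abelian scheme over a smooth variety over a number field. If the Galois image at a closed point is open in the image of the fundamental group on the $\ell$-adic Tate module for one $\ell$, then the same holds on the adelic Tate module. For the family of all smooth plane curves of degree $d$, the adelic image of the fundamental group is open in $\GSp_{2g}(\widehat\ZZ)$ by \cite{Bea86}. So the adelic image of $J$ is open.

By Deligne \cite{Del82}, for every prime the Mumford--Tate group contains the identity component of the Zariski closure of the Galois image. It is contained in $\GSp_{2g}$, so the two groups are equal.

(2) The cohomology of $X$ is the sum of $H^{n-1}$ and the span of the powers of the hyperplane class. A Tate class on $X^k$ over a number field is fixed by an open subgroup of $\Sp$, and hence by $\Sp$. By the first fundamental theorem of invariant theory, it is a polynomial in hyperplane classes and pull-backs of the symplectic form in $H^{n-1}\otimes H^{n-1}$. That form is the class of the diagonal minus a combination of products of hyperplane classes. So every Tate class is algebraic.
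\end{proof}

\begin{thebibliography}{LSTX19}

\bibitem[BBK26]{BBK26}
G.~Blachar, E.~Breuillard and G.~Kozma.
Galois groups of random polynomials of large degree.
arXiv:2609.40123, 2026.

\bibitem[BC22]{BC22}
J.-B.~Bost and F.~Charles.
Quasi-projective and formal-analytic arithmetic surfaces.
arXiv:2206.14242, 2022.

\bibitem[Bea86]{Bea86}
A.~Beauville.
Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes.
In \emph{Lecture Notes in Math.} 1194, pages 8--18. Springer, 1986.

\bibitem[Ber93]{Ber93}
V.~G. Berkovich.
\'Etale cohomology for non-Archimedean analytic spaces.
\emph{Publ. Math. IH\'ES}, 78:5--161, 1993.

\bibitem[BGS94]{BGS94}
J.-B.~Bost, H.~Gillet and C.~Soul\'e.
Heights of projective varieties and positive Green forms.
\emph{J. Amer. Math. Soc.}, 7:903--1027, 1994.

\bibitem[BKK23]{BKK23}
L.~Bary-Soroker, D.~Koukoulopoulos and G.~Kozma.
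Irreducibility of random polynomials: general measures.
\emph{Invent. Math.}, 233:1041--1120, 2023.

\bibitem[Bos99]{Bos99}
J.-B.~Bost.
Potential theory and Lefschetz theorems for arithmetic surfaces.
\emph{Ann. Sci. \'Ecole Norm. Sup.}, 32:241--312, 1999.

\bibitem[BV19]{BV19}
E.~Breuillard and P.~P. Varj\'u.
Irreducibility of random polynomials of large degree.
\emph{Acta Math.}, 223:195--249, 2019.

\bibitem[Cad15]{Cad15}
A.~Cadoret.
An open adelic image theorem for abelian schemes.
\emph{Int. Math. Res. Not.}, 2015.

\bibitem[Cha89]{Cha89}
M.~Chardin.
Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique.
\emph{Bull. Soc. Math. France}, 117:305--318, 1989.

\bibitem[Del82]{Del82}
P.~Deligne.
Hodge cycles on abelian varieties.
In \emph{Lecture Notes in Math.} 900, pages 9--100. Springer, 1982.

\bibitem[Dim19]{Dim19}
V.~Dimitrov.
A proof of the Schinzel--Zassenhaus conjecture on polynomials.
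arXiv:1912.12545, 2019.

\bibitem[Eke91]{Eke91}
T.~Ekedahl.
An infinite version of the Chinese remainder theorem.
\emph{Comment. Math. Univ. St. Paul.}, 40:53--59, 1991.

\bibitem[FKS23]{FKS23}
J.~Fox, M.~Kwan and H.~Spink.
Geometric and o-minimal Littlewood--Offord problems.
\emph{Ann. Probab.}, 51, 2023.

\bibitem[GK10]{GK10}
L.~Guth and N.~H. Katz.
Algebraic methods in discrete analogs of the Kakeya problem.
\emph{Adv. Math.}, 225:2828--2839, 2010.

\bibitem[Kis99]{Kis99}
M.~Kisin.
Local constancy in $p$-adic families of Galois representations.
\emph{Math. Z.}, 230:569--593, 1999.

\bibitem[Kog26]{Kog26}
C.~Kogler.
The Odlyzko--Poonen conjecture on irreducibility of random polynomials.
arXiv:2609.26771, 2026.

\bibitem[Kon92]{Kon92}
S.~V. Konyagin.
Estimates for Gaussian sums and Waring's problem modulo a prime.
\emph{Trudy Mat. Inst. Steklov.}, 198:111--124, 1992.

\bibitem[LSTX19]{LSTX19}
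A.~Landesman, A.~Swaminathan, J.~Tao and Y.~Xu.
Surjectivity of Galois representations in rational families of abelian varieties.
\emph{Algebra Number Theory}, 13, 2019.

\bibitem[MY25]{MY25}
M.~Michelen and O.~Yakir.
Limit law for root separation in random polynomials.
Preprint, 2025.

\bibitem[OP93]{OP93}
A.~M. Odlyzko and B.~Poonen.
Zeros of polynomials with $0,1$ coefficients.
\emph{Enseign. Math.}, 39:317--348, 1993.

\bibitem[Poo04]{Poo04}
B.~Poonen.
Bertini theorems over finite fields.
\emph{Ann. of Math.}, 160:1099--1127, 2004.

\bibitem[Ser89]{Ser89}
J.-P.~Serre.
\emph{Lectures on the Mordell--Weil theorem}.
Vieweg, 1989.

\bibitem[SGA1]{SGA1}
A.~Grothendieck.
\emph{Rev\^etements \'etales et groupe fondamental}.
Lecture Notes in Math. 224. Springer, 1971.

\bibitem[SGA7]{SGA7}
P.~Deligne and N.~Katz.
\emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}.
Lecture Notes in Math. 340. Springer, 1973.

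\bibitem[She26]{She26}
J.~Shen.
The resultant distribution method: universality for $p$-adic random matrices and polynomials.
arXiv:2608.06576, 2026.

\bibitem[Shm23]{Shm23}
R.~Shmueli.
The expected number of roots over the field of $p$-adic numbers.
\emph{Int. Math. Res. Not.}, 2023.

\bibitem[TV06]{TV06}
T.~Tao and V.~Vu.
\emph{Additive combinatorics}.
Cambridge University Press, 2006.

\bibitem[Zar00]{Zar00}
Yu.~G. Zarhin.
Hyperelliptic Jacobians without complex multiplication.
\emph{Math. Res. Lett.}, 7:123--132, 2000.

\end{thebibliography}

\end{document}
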